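\documentclass[12pt]{amsart}

\usepackage{amsmath, amssymb, amsthm, enumitem}
\usepackage[parfill]{parskip}
\usepackage[colorlinks]{hyperref}
\usepackage[nameinlink]{cleveref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{quest}[thm]{Question}
\numberwithin{equation}{section}

\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[The length spectrum of moduli space in large genus]{On the length spectrum of moduli space in large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $N_g(T)$ be the number of closed Teichm\"uller geodesics of length at most $T$ in the moduli space of genus $g$. We find the asymptotics of $\log N_g(T)$ when $g$ and $T$ go to infinity together: it is $2g\log g$ if $T\ll\log g$ and $6gT$ if $T\gg\log g$. The $n$th shortest geodesic has bounded length for $n\le g^{(2-\epsilon)g}$, but length of order $\log g$ for $n\approx g^{(2+\epsilon)g}$. The formula of Eskin and Mirzakhani is too small by a superexponential factor at least until $T$ approaches $\frac23\log g$. The upper bounds come from an inequality between the normalized dilatation of a pseudo-Anosov map and the lengths of the fans in its veering triangulation.
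\end{abstract}

\maketitle

\section{Introduction}

A \textit{pseudo-Anosov} map $f$ of the closed oriented surface $S_g$ of genus $g\ge2$ stretches one measured foliation by a factor $\lambda(f)>1$, its \textit{dilatation}, and shrinks a transverse one by the same factor. Conjugacy classes of these maps correspond to the closed oriented geodesics, primitive or not, on the moduli space $\mathcal M_g$ with the Teichm\"uller metric. The geodesic of $f$ has length $\log\lambda(f)$. We write
$$N_g(T)=\#\{\text{conjugacy classes of pseudo-Anosov } f:S_g\to S_g \text{ with } \log\lambda(f)\le T\}.$$

The minimum dilatation problem asks where this function first becomes positive. This happens at $T$ of order $1/g$ by a theorem of Penner \cite{Pen91}, and Hironaka's golden ratio conjecture \cite{Hir10} predicts the constant. At the other end of the spectrum, Eskin and Mirzakhani \cite{EM11} proved that for \emph{fixed} $g$,
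\begin{equation}\label{eq:EM}
N_g(T)\sim\frac{e^{(6g-6)T}}{(6g-6)T}\qquad\text{as }T\to\infty.
\end{equation}
The first statement is about large genus and the second is about large length. This suggests

\begin{quest}\label{quest:main}
How does $N_g(T)$ grow when $g$ and $T$ are both large? From which length onwards is it governed by the exponent $6g-6$?
\end{quest}

Our main theorem shows that there are two regimes, separated at the scale $\log g$.

\begin{thm}\label{thm:main}
Suppose $g\to\infty$ and $T\to\infty$. Then
$$\log N_g(T)\sim\begin{cases}2g\log g&\text{if }T/\log g\to0,\\ 6gT&\text{if }T/\log g\to\infty.\end{cases}$$
\end{thm}

It is deduced from the following estimates.

\begin{thm}\label{thm:estimates}
There is an absolute constant $C$ such that for all $g\ge2$ and $T\ge1$,
\begin{enumerate}
\item $\big|\log N_g(T)-(6g-6)T\big|\le Cg\log(gT)$,
\item $\log N_g(T)\le2g\log g+CgT$.
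\end{enumerate}
Moreover, for every $\epsilon>0$ there is a $D$ such that for all $g,T\ge D$,
\begin{enumerate}[resume]
\item $\log N_g(T)\ge(1-\epsilon)(2g\log g+3gT)$.
\end{enumerate}
\end{thm}

One consequence is a sharp threshold in the length spectrum.

\begin{cor}\label{cor:threshold}
List the closed geodesics of $\mathcal M_g$ by increasing length, and let $\ell_g(\alpha)$ be the length of the one in position $\lceil g^{\alpha g}\rceil$. If $0<\alpha<2$, then $\ell_g(\alpha)$ stays bounded as $g\to\infty$. If $\alpha>2$, then for large $g$,
$$\frac{\alpha-2}{C}\log g\le\ell_g(\alpha)\le\Big(\frac{\alpha-2}{3}+o(1)\Big)\log g.$$
\end{cor}

Another is that \eqref{eq:EM} is far from the truth for a long time.

\begin{cor}\label{cor:excess}
Let $\epsilon>0$. If $g$ and $T$ are large enough in terms of $\epsilon$, and $T\le(\frac23-\epsilon)\log g$, then $N_g(T)\ge g^{\epsilon g}e^{(6g-6)T}$.
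\end{cor}

The geodesics that prove \Cref{thm:estimates}(3) are all products of two multitwists. So on a logarithmic scale, Thurston's construction \cite{Thu88} accounts for the whole spectrum in the range $1\ll T\ll\log g$.

Two things are not proved here. When $T$ is comparable to $\log g$, our upper and lower bounds differ by a constant factor. Also, we make no progress on the golden ratio conjecture itself. See \Cref{sec:questions}.

\subsection{Previous work}

For fixed genus, exponential bounds on $N_g(T)$ go back to Veech \cite{Vee86}, and \eqref{eq:EM} was extended to strata by Eskin, Mirzakhani, and Rafi \cite{EMR19}. These results do not control the dependence on $g$.

For large genus, Farb, Leininger, and Margalit \cite{FLM11} showed that maps with $g\log\lambda\le L$ come from finitely many fibered $3$-manifolds once their singularities are punctured. Leininger and Margalit \cite{LM13} deduced that for each fixed large $L$, the number $N_g(L/g)$ lies between two polynomials in $g$ whose degrees go to infinity with $L$. This is the closest earlier work, and it concerns lengths tending to zero.

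The quantity $g^{2g}$ is familiar as the size of moduli space. Fletcher, Kahn, and Markovi\'c \cite{FKM13} showed that, up to exponential factors, it is the number of balls of a fixed radius needed to cover the thick part. \Cref{cor:threshold} says that it is also where the supply of geodesics of bounded length runs out.

\subsection{Bounds on stacks of veering tetrahedra}

The finiteness theorem of \cite{FLM11} was made effective through veering triangulations, in \cite{Ago11}, \cite{AT24}, and \cite{Tsa23}. Let $f$ be fully punctured, with \textit{normalized dilatation} $P=\lambda^{|\chi|}$. Tsang \cite[Theorem 1.7]{Tsa23} proved that its veering triangulation has at most $\frac12P^2$ tetrahedra. In \cite[Section 7.3]{Tsa23} he suggested that fan and toggle tetrahedra should enter such a bound in different ways.

A polynomial bound in $P$ is too weak for counting, since $P$ can be as large as $e^{(6g-6)T}$. We use a multiplicative bound of the kind that Tsang suggested. Each side of each edge of the triangulation carries a \textit{stack} of tetrahedra (\Cref{defn:stack}).

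\begin{thm}\label{thm:stacks}
Let $f$ be a fully-punctured pseudo-Anosov map with normalized dilatation $P$. The product of the lengths of all the stacks in its veering triangulation is at most $P^8$. In particular there are at most $12\log P$ toggle tetrahedra.
\end{thm}

\subsection{Ideas in the proof of \Cref{thm:estimates}}

A pseudo-Anosov map is determined by a triangulation of the surface and a sequence of flips. There are about $g^{2g}$ triangulations. We choose the triangulation so that no run of fan tetrahedra is interrupted, in the spirit of Zorich's acceleration of Rauzy induction \cite{Zor96}. The flips can then be recovered from the stack lengths, which take $O(gT)$ bits to write down by \Cref{thm:stacks}. This gives (2). To get the exponent $6g-6$ in (1), we instead estimate the volume of the set of measures that split in the same way. This is a version, uniform in the genus, of the Jacobian argument used for interval exchanges \cite{Vee86}.

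For (3), we start from square-tiled surfaces with one cylinder, which are plentiful but give large dilatations because their curves are long. A few extra handles are enough to cut all the curves into short ones. For the lower bound in (1), we turn each weighted multicurve into a mapping class of about the same size, and close this up to a pseudo-Anosov map with a bounded number of twists. In both constructions the twisting creates flat cylinders of definite modulus. There are few such cylinders, and this keeps our maps from being conjugate to each other.

{\bf Outline of paper.} \Cref{sec:background} collects background. \Cref{sec:stacks} proves \Cref{thm:stacks}. The upper bounds are in \Cref{sec:upper}, and the lower bounds and the corollaries are in \Cref{sec:lower}. \Cref{sec:questions} lists open questions.

{\bf Notational conventions.} Throughout,
\begin{itemize}
\item $C$ denotes an absolute constant, which may change from line to line.
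\item A \textit{curve} is an essential simple closed curve, and $T_c$ is the Dehn twist about $c$. Two curves \textit{cross} if their intersection number $i(\cdot,\cdot)$ is positive. We extend $i$ additively to finite collections of curves.
\item A graph in $S_g$ is \textit{cellular} if its complementary regions are discs.
\end{itemize}

\section{Background}\label{sec:background}

\subsection{Layers of veering triangulations}\label{subsec:layers}

Let $f$ be a fully-punctured pseudo-Anosov map on a surface of Euler characteristic $-x$. When $f$ is obtained by puncturing a map of $S_g$ at its singularities, we have $x\le6g-6$. Choose the invariant flat structure so that $f$ divides horizontal lengths by $\lambda$. The \textit{width} $w(e)$ of a saddle connection $e$ is its horizontal length.

Lift the veering triangulation of the mapping torus to the infinite cyclic cover dual to the fiber. Its edges are saddle connections and its tetrahedra are diagonal flips, so we call them \textit{flips}. A \textit{layer} is a triangulation of the surface by these edges. It has $3x$ edges and $2x$ triangles. We use the following standard facts; see \cite[Sections 3 and 4]{Ago11}, \cite{Gue16}, and \cite[Section 3]{MT17}.

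\begin{itemize}
\item In each triangle, the width of one side, the \textit{long} side, is the sum of the widths of the other two. The flips \textit{available} at a layer are those of its \textit{large} edges, meaning the edges that are long in both adjacent triangles.
\item Each triangle is created by one flip and destroyed by one flip. Order the flips by requiring the former to precede the latter. Write $W(\phi)$ for the width of the edge removed by $\phi$. Then $W$ decreases along this order, and there are finitely many flips modulo $f$.
\item Let $I_\theta=\{\phi:W(\phi)>\theta\}$. An \textit{ideal} is a set of flips that is closed under taking predecessors and differs from $I_1$ by a finite set. Layers correspond to ideals. The flips available at an ideal are the minimal ones outside it. If $I\subset I'$, one passes from the layer of $I$ to that of $I'$ by performing $I'\setminus I$ in any compatible order.
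\end{itemize}

Develop the quadrilateral of a flip $\phi$ in the plane, so that its vertices have horizontal coordinates $0<p<q<W$, where $W=W(\phi)$. The side from $0$ to $p$ and the side from $q$ to $W$ are opposite each other. We say that $\phi$ \textit{keeps} these two sides. The other two become the long sides of the new triangles. Set
$$\alpha_1(\phi)=\frac pW,\qquad\beta(\phi)=\frac{q-p}{W},\qquad\alpha_2(\phi)=\frac{W-q}{W}.$$
These are the relative widths of the kept sides and the new edge, and they add up to $1$. The \textit{outcome} of $\phi$ is the information of which pair of opposite sides it keeps.

Every triangle thus has a long side, a \textit{young} side which was created with the triangle, and an \textit{old} side which was kept. A \textit{marked} triangulation is one with these three labels in each triangle. A flip is a \textit{fan} if it keeps both old sides of its quadrilateral, and a \textit{toggle} otherwise.

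\begin{defn}\label{defn:stack}
Fix an edge $e$ and one of its two sides. The \textit{stack} on this side is the sequence of flips whose quadrilaterals lie on this side of $e$ and have $e$ in their boundary. If its length is $n$, then the first $n-1$ of these flips keep $e$ and the last one makes $e$ long. The stack is \textit{long} if $n\ge2$.
\end{defn}

The old sides in a layer correspond to the long stacks that have begun but not ended. Every toggle ends a long stack. The first flip of a long stack keeps a young side, so it is a toggle. By \cite[Observation 2.6]{FG13} (see \cite[Proposition 2.3]{Tsa23}), these notions of fan and toggle agree with the usual ones.

\begin{lemma}\label{lemma:triangulations}
Up to orientation-preserving homeomorphism, there are at most $C^gg^{2g}$ marked triangulations of $S_g$ with at most $4g-4$ vertices.
\end{lemma}
\begin{proof}
Gluing the $2x$ triangles along a dual spanning tree gives a triangulated $2m$-gon, where $m=x+1\le6g$. There are at most $C^g$ such polygons with markings. By \cite{HZ86}, the number of side pairings that produce genus $g$ is
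$$\frac{(2m)!}{(m+1)!\,(m-2g)!}\cdot[z^{2g}]\Big(\frac{z/2}{\tanh(z/2)}\Big)^{m+1}\le4^mm^{2g}\cdot2^{m+1},$$
where the coefficient is bounded by Cauchy's estimate on $|z|=1$.
\end{proof}

\subsection{Cylinders and annular projections}

Now let $f$ be a pseudo-Anosov map of $S_g$. A maximal flat cylinder in its flat structure is \textit{fat} if its modulus is at least $2$ at some point of the axis of $f$. We also call its core curve fat.

\begin{lemma}\label{lemma:fat}
There are at most $5g\log\lambda$ orbits of fat cylinders under $f$.
\end{lemma}
\begin{proof}
Moduli change by a factor of at most $e^{2t}$ in time $t$. So a fat cylinder has modulus greater than $1$ during a time interval of length $\log2$. If the cores of two cylinders cross, the circumference of each is at least the height of the other, so the product of their moduli is at most $1$. Hence at most $3g-3$ cylinders have modulus greater than $1$ at any one time. Integrate over a period.
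\end{proof}

For curves $y,z$ crossing a curve $c$, let $d_c(y,z)$ be the diameter of their projections to the annular cover of $c$. This satisfies the triangle inequality, and the following properties hold in every genus.
\begin{enumerate}[label=(P\arabic*)]
\item $d_c(y,z)\le2$ if $y$ and $z$ do not cross, and $d_c(y,T_c^ny)\ge|n|$ \cite[Section 2]{MM00}.
\item If $c,y,z$ cross pairwise and $d_c(y,z)\ge10$, then $d_y(c,z)\le4$. This is Behrstock's inequality with Leininger's constants \cite{Man13}.
\item Given $y$ and $z$, only finitely many $c$ have $d_c(y,z)\ge20$ \cite[Section 5]{BBF15}.
\end{enumerate}

The next lemma is well known; compare \cite{CRS08}. We include the argument to show that the constant does not depend on $g$.

\begin{lemma}\label{lemma:twistfat}
There is an absolute constant $m_0$ such that if $d_c(f^{-n}y,f^ny)\ge m_0$ for some curve $y$ and all large $n$, then $c$ is fat.
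\end{lemma}
\begin{proof}
The geodesics $f^{\pm n}y$ accumulate on the two invariant laminations. So in the annular cover of $c$, there are a nonsingular horizontal leaf and a nonsingular vertical leaf that run from end to end and meet at least $m_0-C$ times. Let $Z$ be the maximal cylinder of $c$ in this cover, or its geodesic representative if there is no cylinder. By convexity, each leaf meets $Z$ in a connected set.

Suppose two consecutive intersection points lie on the same side of $Z$. The segments between them form an embedded essential loop with corners of angles $\pi/2$ and $3\pi/2$. Apply Gauss--Bonnet to the annulus between this loop and $Z$. It shows that the annulus has no cone points, and that the boundary of $Z$ is straight on this side. This contradicts maximality. So all but two of the intersection points lie in $Z$.

At the time when $c$ has slope $\pm1$, the two leaves meet at most $2\operatorname{mod}(Z)+1$ times in $Z$. Hence $\operatorname{mod}(Z)\ge2$ if $m_0$ is large.
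\end{proof}

\section{Long stacks}\label{sec:stacks}

In this section $f$ is fully punctured and $P=\lambda^x$.

\subsection{Bounding the lengths of the stacks}

\begin{proof}[Proof of \Cref{thm:stacks}]
Pass from the layer of $I_\lambda$ to the layer of $I_1=f(I_\lambda)$. This performs one flip from each $f$-orbit, and divides all widths by $\lambda$. A flip $\phi$ multiplies the product of the widths of the $3x$ edges by $\beta$. It multiplies the product of the widths of the long sides of the $2x$ triangles by $(1-\alpha_1)(1-\alpha_2)$. Taking products over the $f$-orbits of flips, we get
\begin{equation}\label{eq:products}
\prod_\phi\beta(\phi)=P^{-3},\qquad\prod_\phi(1-\alpha_1(\phi))(1-\alpha_2(\phi))=P^{-2}.
\end{equation}
The second identity gives $\sum_\phi(\alpha_1(\phi)+\alpha_2(\phi))\le2\log P$.

Consider a stack of length $n$ on an edge $e$, and let $\phi_e$ be the flip that created $e$. Let $s$ be the sum of $w(e)/W(\phi)$ over the first $n-1$ flips $\phi$ of the stack. These flips come after $\phi_e$, so each term is at least $\beta(\phi_e)$. Hence
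$$n\le1+\frac{s}{\beta(\phi_e)}\le\frac{\exp(s)}{\beta(\phi_e)}.$$
Multiply over the $f$-orbits of stacks. Each edge has two stacks, and the numbers $s$ add up to $\sum_\phi(\alpha_1(\phi)+\alpha_2(\phi))$. So $\prod n\le P^2\cdot P^6$.

It follows that there are at most $8\log_2P\le12\log P$ orbits of long stacks. Every toggle ends a long stack, so the same bound holds for toggles.
\end{proof}

\subsection{Saturated layers}

An ideal is \textit{saturated} if no fan is available at it. Starting from any ideal, we reach a saturated one by performing available fans for as long as possible. This process stops, because fans begin no long stacks and each fan advances one of the finitely many already in progress. The result is the smallest saturated ideal containing the given one. We call it the \textit{saturation}.

\begin{lemma}\label{lemma:saturated}
After rescaling all widths by a constant, there are ideals $I\subset I'=f(I)$, with layers $\Delta$ and $\Delta'=f(\Delta)$, such that:
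\begin{enumerate}[label=(\alph*)]
\item Each $f$-orbit of flips has exactly one member in $I'\setminus I$.
\item A flip available at an ideal between $I$ and $I'$ either belongs to $I'$, or is a toggle available at $I'$.
\item A toggle belongs to $I'$ if and only if $W>1$. At most $27x$ toggles have $\frac13\le W\le3$.
\item Every edge of $\Delta$ has width between $\lambda^{1-6x}$ and $\lambda$.
\end{enumerate}
\end{lemma}
\begin{proof}
The values of $\log W$ on toggles are invariant under translation by $\log\lambda$. By \Cref{thm:stacks}, there are at most $12x\log\lambda$ of them in a period, counted with multiplicity. So some interval of length $\log9$ contains at most $27x$ of them. Rescale so that this interval is centered at $0$.

Let $I$ and $I'$ be the saturations of $I_\lambda$ and $I_1$. Then $I\subset I'=f(I)$. Since $I_\lambda\subset I\subset I_\theta$ for some $\theta>0$, we have (a). Part (b) holds because $I'$ is saturated, and (c) holds because saturation adds only fans.

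For (d), the widest edge of $\Delta$ is large and its flip is not in $I_\lambda$, so its width is at most $\lambda$. By \eqref{eq:products}, every flip has $\beta\ge\lambda^{-3x}$. Let $e$ be the old side of a triangle of $\Delta$. Its stack began with a toggle in $I$, so $W(\phi_e)>\lambda$ and $w(e)\ge\lambda^{1-3x}$. The long side of the triangle is wider than $e$. The flip that created the triangle has $W>w(e)$, so the young side has width at least $\lambda^{1-6x}$.
\end{proof}

\section{Upper bounds}\label{sec:upper}

Let $f$ be a pseudo-Anosov map of $S_g$ with $\log\lambda\le T$, where $T\ge1$. Puncture it at its singularities and apply \Cref{lemma:saturated}. Suppose we know $\Delta$, and the flips leading from $\Delta$ to $\Delta'$. Then $f$ is determined by the image of one oriented edge, which leaves at most $6x$ possibilities.

Both of our upper bounds find these flips by the following \textit{exploration}. Number the edges of $\Delta$, and let a new edge inherit the number of the one it replaces. At each step, take the first large edge that has not been frozen.
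\begin{itemize}
\item If its flip is a fan, perform it.
\item If its flip is a toggle, perform it if it belongs to $I'$, and freeze the edge otherwise.
\end{itemize}
Stop when all large edges are frozen. By \Cref{lemma:saturated}(b), the exploration ends at $\Delta'$. To run it, one needs the outcome of each flip that is examined, and one decision for each toggle that is examined.

\subsection{Counting by stack lengths}

\begin{prop}\label{prop:upperstacks}
$N_g(T)\le g^{2g}e^{CgT}$.
\end{prop}
\begin{proof}
By \Cref{lemma:triangulations}, it suffices to show that given the marked triangulation $\Delta$, the exploration can be run from a binary string of length at most $CgT$.

Call a long stack of length $n$ \textit{ripe} once its first $n-1$ flips have been performed. We attach a counter to each long stack in progress. If the stack is ripe or finished at $I'$, the counter is the number of further flips it needs in order to be ripe. Otherwise the counter is $\infty$. A counter goes down by one each time its side is kept.

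The counters determine every outcome. If an old side of the quadrilateral has counter $0$, then the flip is a toggle that does not keep this side. If not, the flip is the fan that keeps both old sides.

The string lists the counters of the $2x$ old sides of $\Delta$. After that, in the order needed, it lists one bit for each toggle examined and a counter for each long stack that begins. At most $12\log P$ toggles are performed and at most $x$ are frozen. At most $12\log P$ long stacks begin.

A listed counter can be different from $0$ and $\infty$ only if its stack becomes ripe during $I'\setminus I$. By \Cref{lemma:saturated}(a), this happens for just one stack in each $f$-orbit. Such a counter is less than the length $n$ of the stack, so it takes at most $C\log n$ bits in a prefix code. By \Cref{thm:stacks}, the total length is at most $C(x+\log P)\le CgT$.
\end{proof}

\subsection{Counting by volume}

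\begin{prop}\label{prop:uppervolume}
$N_g(T)\le(gT)^{Cg}e^{(6g-6)T}$.
\end{prop}
\begin{proof}
Let $\Delta_+$ be obtained from $\Delta$ by performing all the flips available at $\Delta$, and define $\Delta'_+=f(\Delta_+)$ in the same way. By \Cref{lemma:saturated}(b), the layers $\Delta$ and $\Delta_+$ lie below $\Delta'_+$, and so does every flip examined in the exploration.

The \textit{type} of $f$ consists of the marked triangulation $\Delta$ with a numbering of its edges, the outcomes of the flips from $\Delta$ to $\Delta_+$, and the integers $k_e=\lfloor\log_2w(e)\rfloor$ for $e\in\Delta_+$. These widths lie between $\lambda^{1-9x}$ and $\lambda$, by \Cref{lemma:saturated}(d) and the bound $\beta\ge\lambda^{-3x}$. So there are at most $(gT)^{Cg}$ types. Fix one of them.

Let $V$ be the space of real weights $y=(y_e)$ on the edges of $\Delta$ such that in each triangle, the weight of the long side is the sum of the other two. This is the weight space of the dual train track. Its dimension $d$ is $x$ if the track is non-orientable and $x+1$ if it is orientable \cite[Section 2.1]{PH92}. In the orientable case every singularity has at least four prongs, so $x\le4g-4$. Thus $d\le6g-6$ in both cases. The set
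$$Q=\{y\in V:|y_e|\le3\cdot2^{k_e}\text{ for all }e\in\Delta_+\}$$
defined below in terms of flipped weights will depend only on the type.

A flip with a given outcome carries weights to weights: the new edge gets the weight of the old edge minus the weights of the two kept sides. This is a linear isomorphism that preserves the integer lattices. So for $f$ of our type, each edge $e$ occurring between $\Delta$ and $\Delta'_+$ defines a linear function $y_e$ on $V$. For $e\in\Delta_+$ it depends only on the type, and $Q$ is a bounded neighborhood of $0$. The widths form a point $w\in V$. Let
$$R_f=\{y\in V:|y_e-w(e)|\le\tfrac12w(e)\text{ for all }e\in\Delta'_+\}.$$
Undoing a flip expresses a weight as a sum of three later weights. Hence for $y\in R_f$,
\begin{equation}\label{eq:close}
\tfrac12w(e)\le y_e\le\tfrac32w(e)\quad\text{for every edge $e$ occurring between $\Delta$ and $\Delta'_+$}.
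\end{equation}
In particular $R_f\subset Q$.

The isomorphism $f:\Delta_+\to\Delta'_+$ defines an automorphism $A$ of $V$ by $(Ay)_{f(e)}=y_e$. It preserves the integer lattice, hence volume. Since $w(f(e))=w(e)/\lambda\ge2^{k_e}/\lambda$, the set $R_f$ contains $w+A(\frac1{6\lambda}Q)$. Therefore
\begin{equation}\label{eq:volume}
\vol(R_f)\ge(6e^T)^{-(6g-6)}\vol(Q).
\end{equation}

We claim that a point $y\in Q$ lies in $R_f$ for at most $C^g$ conjugacy classes of our type. Run the exploration using $y$. By \eqref{eq:close}, each flip examined has the unique outcome that gives the new edge positive weight, so $y$ determines the outcomes. Now consider a toggle that removes an edge $e$. By \eqref{eq:close} and \Cref{lemma:saturated}(c), it must be performed if $y_e>\frac32$ and frozen if $y_e\le\frac12$. In the remaining case $\frac13\le w(e)\le3$, and this occurs at most $27x$ times. So $y$ and at most $27x$ further bits determine the exploration, which proves the claim.

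Comparing with \eqref{eq:volume}, each type contains at most $C^g(6e^T)^{6g-6}$ conjugacy classes.
\end{proof}

\section{Lower bounds}\label{sec:lower}

\subsection{Products of two multitwists}

A \textit{configuration} is a pair $(A,B)$ of finite collections of disjoint simple closed curves on a closed oriented surface, meeting transversely, such that $A\cup B$ is a cellular $4$-valent graph with no bigon faces. Parallel curves are allowed. We consider configurations up to orientation-preserving homeomorphism. A configuration is determined by its ribbon graph, and we will modify configurations by modifying their ribbon graphs. The \textit{length} of a curve in $A$ or $B$ is the number of vertices on it.

\begin{lemma}\label{lemma:thurston}
Let $(A,B)$ be a configuration on $S_g$ whose curves have length at most $L$. Then $f=T_A^4T_B^{-4}$ is pseudo-Anosov with $\lambda\le2+16L^2$. Each conjugacy class arises in this way from at most $5g\log\lambda$ configurations.
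\end{lemma}
\begin{proof}
We recall Thurston's construction \cite{Thu88}. Let $\mu\le L$ be the operator norm of the intersection matrix of $A$ and $B$. There is a flat structure, with one rectangle for each vertex, in which the curves of $A$ and $B$ are the cores of horizontal and vertical cylinders of modulus $1/\mu$. All cone angles are at least $2\pi$, since there are no bigons. With $s=4\mu$, the maps $T_A^4$, $T_B^{-4}$, and $f$ are affine with derivatives
$$U=\begin{bmatrix}1&s\\0&1\end{bmatrix},\qquad U'=\begin{bmatrix}1&0\\s&1\end{bmatrix},\qquad Df=\begin{bmatrix}1+s^2&s\\s&1\end{bmatrix}.$$
This gives the first statement.

The matrix $Df$ is symmetric, and its expanding direction makes an angle $\vartheta$ with the horizontal, where $\tan2\vartheta=2/s$. Along the axis of $f$, the modulus of a cylinder of $A$ therefore reaches $1/(\mu\sin2\vartheta)\ge s/(2\mu)=2$. So each curve of $A$ lies in a fat cylinder.

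The map $f$ and this one cylinder determine the configuration. Indeed, $U$ is the only unipotent matrix fixing the direction of the cylinder for which $U^{-1}Df$ has trace $2$. Then $U'=U^{-1}Df$ gives the direction of $B$. The curves of $A$ are found by cutting each maximal cylinder in their direction into cylinders on which $U$ acts as a fourth power of a Dehn twist, and likewise for $B$. Replacing the cylinder by an $f$-translate gives a homeomorphic configuration. Now apply \Cref{lemma:fat}.
\end{proof}

\begin{prop}\label{prop:lowertwists}
For every $\epsilon>0$, if $g$ and $T$ are large enough then $\log N_g(T)\ge(1-\epsilon)(2g\log g+3gT)$.
\end{prop}
\begin{proof}
Let $\eta>0$ be small and let $K\ge1$ be an integer. Set $k=\lceil K/\eta\rceil$ and $g'=\lfloor(1-C_1\eta)g\rfloor$, where the absolute constant $C_1$ is chosen in Step 2. We assume that $g$ is large in terms of $\eta$.

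\textit{Step 1: many configurations with long curves.} We use the description of square-tiled surfaces by ribbon graphs, as in \cite{DGZZ21}. By \cite{WL72}, the number of rooted trivalent ribbon graphs of genus $g'$ with one face is
$$\frac{2\,(6g'-3)!}{12^{g'}\,g'!\,(3g'-2)!}\ge C^{-g'}(g')^{2g'}.$$
Take one of them and give its $6g'-3$ edges lengths in $\{1,\dots,K\}$, with total $\ell$. Take also the one-vertex ribbon graph of genus one with edge lengths $1$ and $\ell-1$. Join the two by a flat cylinder of height $1$ and circumference $2\ell$, matching integer points.

The result is a surface of genus $g'+1$ tiled by $2\ell\le12g'K$ unit squares, with all cone angles at least $2\pi$. The horizontal and vertical midlines of the squares form a configuration. Here $A$ is a single separating curve, so no curve has length $1$. The configuration determines the metric ribbon graph of genus $g'$, up to the choice of root. So we get at least $C^{-g}(g')^{2g'}K^{6g'-3}$ configurations.

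\textit{Step 2: shortening the curves.} Suppose some curve has length $L>2k$. Choose two of its edges so that one of the arcs between them contains $k-1$ vertices. Cut both edges and reconnect them so that the curve splits into two. Then add a \textit{linking curve} to the other collection, which crosses each of the two new edges once, at new vertices $v$ and $v'$. The two pieces now have lengths $k$ and $L-k+2$. The linking curve has length $2$, and all other lengths are unchanged.

The new ribbon graph is connected, because the linking curve joins the two pieces. Every new face has a corner at $v$ or $v'$. If it were a bigon, one of its sides would lie on the linking curve, so its other side would join $v$ to $v'$ along one of the pieces. This is impossible. So we again have a configuration. Only boundedly many vertices and faces have changed, so the genus goes up by at most $C$.

Repeat this until all lengths are at most $2k$. The lengths add up to $4\ell$ at the start, so this takes at most $8\ell/k\le48\eta g$ steps. If $C_1$ is large enough, the final genus is at most $g$. To undo a step, it suffices to name the linking curve and one of two ways to reconnect. So each final configuration comes from at most $(CgK)^{48\eta g+1}$ initial ones.

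\textit{Step 3: correcting the genus.} Given an edge, add a new curve $c$ that crosses it once. Then add a new curve $c'$ that crosses $c$ once and meets nothing else. One of these two additions splits a face and the other merges two faces. So the number of faces is unchanged, and the genus goes up by exactly one. No bigon appears, because the two new vertices are joined only by edges of $c$.

There are at least $4\ell\ge g$ edges. So we can do this on distinct edges until the genus is $g$, after which all lengths are at most $4k$. The curves $c'$ are the only curves of length $1$, so this step can be undone in a unique way.

\textit{Step 4: counting.} Take $K$ as large as possible subject to $2+16(4k)^2\le e^T$. For large $T$, we have $T/2-C\log(1/\eta)\le\log K\le T/2$. By \Cref{lemma:thurston},
\begin{align*}
\log N_g(T)&\ge2g'\log g'+(6g'-3)\log K-(48\eta g+1)\log(CgK)-Cg-\log(5gT)\\
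&\ge(1-C\eta)(2g\log g+3gT)-Cg\log(1/\eta).
\end{align*}
Choose $\eta$ small in terms of $\epsilon$, and then $g$ and $T$ large.
\end{proof}

\subsection{Mapping classes from multicurves}

Fix curves $a,b$ in minimal position that fill $S_g$, with $i(a,b)\le2g$ \cite{AH15}. Write $\Gamma=a\cup b$. For a mapping class $h$, possibly orientation-reversing, set
$$\|h\|=i(\Gamma,h\Gamma).$$

If two collections of curves cross a cellular graph $n$ and $n'$ times, then their intersection number is at most $nn'$. To see this, straighten their arcs inside each face. It follows that $\|h_1h_2\|=i(h_1^{-1}\Gamma,h_2\Gamma)\le\|h_1\|\|h_2\|$. Hence $\lambda(f)\le\|f\|$ for every pseudo-Anosov $f$.

We will use two more facts. First, let $y=\sum n_j\gamma_j$ be a multicurve with positive integer weights, and let $T_y=\prod T_{\gamma_j}^{n_j}$. Then by \cite[Proposition 3.4]{FM12},
\begin{equation}\label{eq:twist}
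i(X,T_yY)\le i(X,Y)+\sum_jn_j\,i(\gamma_j,X)\,i(\gamma_j,Y).
\end{equation}
Second, Negami \cite{Neg01} proved that for any graphs $G_1,G_2$ embedded in $S_g$, some homeomorphic image of $G_1$ crosses $G_2$ at most $Cg|E(G_1)||E(G_2)|$ times; see also \cite{FHM22}. In particular, any graph with $O(g)$ edges can be moved by a homeomorphism to cross $\Gamma$ at most $g^C$ times.

\begin{lemma}\label{lemma:lattice}
For every integer $L\ge1$, there are at least $g^{-Cg}L^{6g-6}$ orientation-preserving mapping classes $h$ with $\|h\|\le g^CL$.
\end{lemma}
\begin{proof}
Consider the weighted multicurves whose Dehn--Thurston coordinates consist of even intersection numbers in $[2,2L]$ and twists in $[1,L]$. There are $L^{6g-6}$ of them. They are all carried by one graph with $O(g)$ edges, each edge being traversed $O(L)$ times. By Negami's theorem, we may assume that each such multicurve $y$ has $i(y,\Gamma)\le g^CL$.

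Let $\gamma$ be the support of $y$, in minimal position with $\Gamma$. The graph $\gamma\cup\Gamma$ is cellular. Delete edges outside $\gamma$ that separate distinct faces, for as long as possible. Then prune leaves and forget vertices of valence two. We get a cellular graph $G\supset\gamma$ with one face in each component of $S_g\setminus\gamma$. So $G$ has at most $2g-2$ faces, and at most $12g$ edges by Euler's formula. A parallel copy of $\Gamma$ crosses $G$ at most $i(\gamma,\Gamma)+4g$ times.

By Negami's theorem, there is an $h_\gamma$ such that $h_\gamma\Gamma$ crosses $G$ at most $g^C$ times. We choose it to depend only on $\gamma$. Then
$$\|h_\gamma\|\le g^CL\qquad\text{and}\qquad i(\gamma,h_\gamma\Gamma)\le g^C.$$
Set $h_y=T_yh_\gamma$. By \eqref{eq:twist}, we have $\|h_y\|\le\|h_\gamma\|+g^Ci(y,\Gamma)\le g^CL$.

We can recover $y$ from $h_y$ and the multicurve $\gamma_0=h_\gamma^{-1}(\gamma)$. Indeed, $\gamma=h_y(\gamma_0)$, and then $T_y=h_yh_\gamma^{-1}$ gives the weights. Now $i(\gamma_0,\Gamma)\le g^C$. Subdivide the faces of $\Gamma$ to get a triangulation with $O(g)$ edges. The normal coordinates of $\gamma_0$ are then at most $g^C$, so there are at most $g^{Cg}$ possibilities for $\gamma_0$. Thus there are at least $g^{-Cg}L^{6g-6}$ distinct classes $h_y$.

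Finally, some of the $h_y$ may reverse orientation. Apply Negami's theorem to a cellular graph with $2g$ edges that is invariant under a reflection. This gives an orientation-reversing $r$ with $\|r\|\le g^C$. Replace each orientation-reversing $h_y$ by $rh_y$, which loses at most a factor of $2$ in the count.
\end{proof}

\subsection{Closing up}

The next proof uses a local-to-global argument for subsurface projections, of the kind found in \cite{Man13} and \cite{CLM12}.

\begin{lemma}\label{lemma:closing}
To each orientation-preserving mapping class $h$, one can assign a pseudo-Anosov map $f$ with $\lambda(f)\le g^C\|h\|$, in such a way that a conjugacy class with dilatation $\lambda$ is assigned to at most $Cg^3(\log\lambda)^2$ classes $h$.
\end{lemma}
\begin{proof}
Let $m=\max\{40,m_0+8\}$, with $m_0$ from \Cref{lemma:twistfat}. If $h(a)$ crosses $a$, let $h'=h$. Otherwise $h(a)$ crosses $b$, and we let $h'=T_b^mh$. In both cases $h'(a)$ crosses $a$, by (P1).

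By (P1) and the triangle inequality, we can choose $m_1,m_2\in\{m,-m\}$ such that
$$d_a(h'^{-1}a,T_a^{m_1}b)\ge m\qquad\text{and}\qquad d_a(b,T_a^{m_2}h'a)\ge m.$$
Set $f=T_a^{m_1}T_b^mT_a^{m_2}h'$. Then $\|f\|\le g^C\|h\|$ by \eqref{eq:twist}, and $f$ determines $h$ up to eight choices.

Define curves $c_j$, for $j\in\mathbb Z$, by
$$c_0=a,\qquad c_1=T_a^{m_1}b,\qquad c_2=T_a^{m_1}T_b^ma,\qquad c_{j+3}=f(c_j).$$
Note that $c_{-1}=h'^{-1}a$. Consecutive curves cross, and $d_{c_j}(c_{j-1},c_{j+1})\ge m$ for all $j$. For $j=0$ and $j=2$ this is the choice of $m_1$ and $m_2$, and for $j=1$ it is (P1).

We claim that for $i<j$, the curves $c_i$ and $c_j$ cross and $d_{c_j}(c_i,c_{j-1})\le4$. This is clear for $j=i+1$. If it holds for $j$, then $d_{c_j}(c_i,c_{j+1})\ge m-4$. So $c_i$ crosses $c_{j+1}$ by (P1), and (P2) gives the claim for $j+1$. The same holds with the order reversed. Therefore
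\begin{equation}\label{eq:order}
d_{c_j}(c_i,c_l)\ge m-8\ \text{ if }i<j<l,\qquad d_{c_j}(c_i,c_l)\le8\ \text{ if }i,l<j\text{ or }i,l>j.
\end{equation}

\textit{The map $f$ is pseudo-Anosov.} Otherwise $f^p(\gamma)=\gamma$ for some curve $\gamma$ and some $p\ge1$. Since $c_0$ and $c_1$ fill, $\gamma$ crosses one of them, say $z_0$. Then it crosses $z_n=f^{pn}(z_0)$ for all $n$. By \eqref{eq:order}, one of $d_{z_n}(\gamma,z_{n+1})$ and $d_{z_n}(\gamma,z_{n-1})$ is at least $10$. These numbers do not depend on $n$, and by symmetry we may assume it is the first. By (P2), we get $d_{z_n}(\gamma,z_{n-1})\le4$ for all $n$. Hence $d_{z_n}(\gamma,z_0)\ge m-12$ for all $n<0$. This contradicts (P3).

\textit{Few of these maps are conjugate.} By \eqref{eq:order} and \Cref{lemma:twistfat}, both $c_0$ and $c_1$ are fat for $f$. Fix a map $f_0$, and suppose $\psi f\psi^{-1}=f_0$. We may compose $\psi$ with a power of $f_0$. So by \Cref{lemma:fat}, there are at most $5g\log\lambda$ possibilities for $\psi(c_0)$, and as many for the $f_0$-orbit of $\psi(c_1)$.

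By \eqref{eq:order}, $\psi(c_1)$ is the only curve $c$ in its orbit with $d_c(\psi c_0,f_0\psi c_0)>8$. So these choices determine $\psi(c_1)$. The curves $\psi(c_0),\psi(c_1)$ and the sign of $m_1$ determine $\psi$ up to the stabilizer of a filling pair, which has order at most $4i(a,b)$. Hence there are at most $Cg^3(\log\lambda)^2$ possibilities for $f=\psi^{-1}f_0\psi$.
\end{proof}

\subsection{Putting everything together}

\begin{proof}[Proof of \Cref{thm:estimates}]
Part (2) is \Cref{prop:upperstacks}, part (3) is \Cref{prop:lowertwists}, and the upper bound in (1) is \Cref{prop:uppervolume}.

For the lower bound in (1), let $L=\lfloor g^{-C_2}e^T\rfloor$, where $C_2$ is a large absolute constant. If $L\ge1$, then \Cref{lemma:lattice} and \Cref{lemma:closing} give
$$N_g(T)\ge\frac{g^{-Cg}L^{6g-6}}{Cg^3T^2}\ge(gT)^{-Cg}e^{(6g-6)T}.$$
If $L=0$, the right hand side is at most $1$ for suitable $C$. In this case we use that $N_g(T)\ge N_g(1)\ge1$, by \cite{HK06}.
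\end{proof}

\begin{proof}[Proof of \Cref{thm:main}, \Cref{cor:threshold}, and \Cref{cor:excess}]
If $T/\log g\to0$, use parts (2) and (3) of \Cref{thm:estimates}. If $T/\log g\to\infty$, then $\log(gT)=o(T)$, and we use part (1).

In \Cref{cor:threshold}, both upper bounds on $\ell_g(\alpha)$ follow from (3), and the lower bound follows from (2). Finally, if $T\le(\frac23-\epsilon)\log g$, then $2g\log g+3gT\ge6gT+3\epsilon g\log g$ and $2g\log g+3gT\le4g\log g$. So (3), applied with $\epsilon/2$, gives \Cref{cor:excess}.
\end{proof}

\section{Discussion and further questions}\label{sec:questions}

\subsection{The critical window}

Let $T=c\log g$ with $c>0$ fixed. \Cref{thm:estimates} shows that all limit points of $\log N_g(T)/(g\log g)$ lie between $\max\{2+3c,\,6c-C\}$ and $\min\{2+Cc,\,6c+C\}$.

\begin{quest}
Does $\log N_g(c\log g)/(g\log g)$ converge? Is the limit equal to $6c$ when $c$ is large?
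\end{quest}

We do not expect the limit to be simply $\max\{2+3c,6c\}$. Heuristically, geodesics along which a cut system of $g$ curves stays short have growth exponent about $5g$; compare \cite{EM11}. There are about $g^g$ ways to pair up the $2g$ resulting holes. This suggests a contribution of $1+5c$, which would be larger near $c=\frac23$.

The term $3gT$ in \Cref{thm:estimates}(3) has half the exponent of \eqref{eq:EM}. It would be interesting to know if it is the true second term.

\begin{quest}
Is $\log N_g(T)=2g\log g+(3+o(1))gT$ when $\log\log g\ll T\ll\log g$?
\end{quest}

\subsection{The golden ratio conjecture}

A counterexample to the golden ratio conjecture would give fully-punctured maps with $P<\big(\frac{1+\sqrt5}{2}\big)^{12}$. \Cref{thm:stacks} bounds the number of toggles and the stack lengths of their veering triangulations. However, the exponent $8$ is much too large for these bounds to lead to a practical enumeration.

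\begin{quest}
What is the smallest exponent for which \Cref{thm:stacks} holds?
\end{quest}

\begin{thebibliography}{DGZZ21}

\bibitem[Ago11]{Ago11} I. Agol, \emph{Ideal triangulations of pseudo-Anosov mapping tori}, Contemp. Math. 560 (2011).

\bibitem[AH15]{AH15} T. Aougab and S. Huang, \emph{Minimally intersecting filling pairs on surfaces}, Algebr. Geom. Topol. 15 (2015).

\bibitem[AT24]{AT24} I. Agol and C. C. Tsang, \emph{Dynamics of veering triangulations: infinitesimal components of their flow graphs and applications}, Algebr. Geom. Topol. 24 (2024).

\bibitem[BBF15]{BBF15} M. Bestvina, K. Bromberg, and K. Fujiwara, \emph{Constructing group actions on quasi-trees and applications to mapping class groups}, Publ. Math. IH\'ES 122 (2015).

\bibitem[CLM12]{CLM12} M. Clay, C. Leininger, and J. Mangahas, \emph{The geometry of right-angled Artin subgroups of mapping class groups}, Groups Geom. Dyn. 6 (2012).

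\bibitem[CRS08]{CRS08} Y.-E. Choi, K. Rafi, and C. Series, \emph{Lines of minima and Teichm\"uller geodesics}, Geom. Funct. Anal. 18 (2008).

\bibitem[DGZZ21]{DGZZ21} V. Delecroix, \'E. Goujard, P. Zograf, and A. Zorich, \emph{Masur--Veech volumes, frequencies of simple closed geodesics, and intersection numbers of moduli spaces of curves}, Duke Math. J. 170 (2021).

\bibitem[EM11]{EM11} A. Eskin and M. Mirzakhani, \emph{Counting closed geodesics in moduli space}, J. Mod. Dyn. 5 (2011).

\bibitem[EMR19]{EMR19} A. Eskin, M. Mirzakhani, and K. Rafi, \emph{Counting closed geodesics in strata}, Invent. Math. 215 (2019).

\bibitem[FG13]{FG13} D. Futer and F. Gu\'eritaud, \emph{Explicit angle structures for veering triangulations}, Algebr. Geom. Topol. 13 (2013).

\bibitem[FHM22]{FHM22} N. Fuladi, A. Hubard, and A. de Mesmay, \emph{Short topological decompositions of non-orientable surfaces}, arXiv:2203.06659.

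\bibitem[FKM13]{FKM13} A. Fletcher, J. Kahn, and V. Markovi\'c, \emph{The moduli space of Riemann surfaces of large genus}, Geom. Funct. Anal. 23 (2013).

\bibitem[FLM11]{FLM11} B. Farb, C. Leininger, and D. Margalit, \emph{Small dilatation pseudo-Anosov homeomorphisms and 3-manifolds}, Adv. Math. 228 (2011).

\bibitem[FM12]{FM12} B. Farb and D. Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem[Gu\'e16]{Gue16} F. Gu\'eritaud, \emph{Veering triangulations and Cannon--Thurston maps}, J. Topol. 9 (2016).

\bibitem[Hir10]{Hir10} E. Hironaka, \emph{Small dilatation mapping classes coming from the simplest hyperbolic braid}, Algebr. Geom. Topol. 10 (2010).

\bibitem[HK06]{HK06} E. Hironaka and E. Kin, \emph{A family of pseudo-Anosov braids with small dilatation}, Algebr. Geom. Topol. 6 (2006).

\bibitem[HZ86]{HZ86} J. Harer and D. Zagier, \emph{The Euler characteristic of the moduli space of curves}, Invent. Math. 85 (1986).

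\bibitem[LM13]{LM13} C. Leininger and D. Margalit, \emph{On the number and location of short geodesics in moduli space}, J. Topol. 6 (2013).

\bibitem[Man13]{Man13} J. Mangahas, \emph{A recipe for short-word pseudo-Anosovs}, Amer. J. Math. 135 (2013).

\bibitem[MM00]{MM00} H. Masur and Y. Minsky, \emph{Geometry of the complex of curves II: hierarchical structure}, Geom. Funct. Anal. 10 (2000).

\bibitem[MT17]{MT17} Y. Minsky and S. Taylor, \emph{Fibered faces, veering triangulations, and the arc complex}, Geom. Funct. Anal. 27 (2017).

\bibitem[Neg01]{Neg01} S. Negami, \emph{Crossing numbers of graph embedding pairs on closed surfaces}, J. Graph Theory 36 (2001).

\bibitem[Pen91]{Pen91} R. Penner, \emph{Bounds on least dilatations}, Proc. Amer. Math. Soc. 113 (1991).

\bibitem[PH92]{PH92} R. Penner and J. Harer, \emph{Combinatorics of train tracks}, Ann. of Math. Stud. 125, 1992.

\bibitem[Thu88]{Thu88} W. Thurston, \emph{On the geometry and dynamics of diffeomorphisms of surfaces}, Bull. Amer. Math. Soc. 19 (1988).

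\bibitem[Tsa23]{Tsa23} C. C. Tsang, \emph{On the set of normalized dilatations of fully-punctured pseudo-Anosov maps}, arXiv:2306.10245.

\bibitem[Vee86]{Vee86} W. Veech, \emph{The Teichm\"uller geodesic flow}, Ann. of Math. 124 (1986).

\bibitem[WL72]{WL72} T. Walsh and A. Lehman, \emph{Counting rooted maps by genus I}, J. Combin. Theory Ser. B 13 (1972).

\bibitem[Zor96]{Zor96} A. Zorich, \emph{Finite Gauss measure on the space of interval exchange transformations. Lyapunov exponents}, Ann. Inst. Fourier 46 (1996).

\end{thebibliography}

\end{document}
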